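\documentclass[reqno,a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}

\title[]{On the Time Sets from which the Schr\"odinger Equation on a Surface Is Observable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\begin{document}

\begin{abstract}
We study how the observability of the Schr\"odinger equation on a closed
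Riemannian manifold depends on the set of times at which the observation is
active. On every closed surface we construct a smooth metric, and open
observation regions, for which the admissible time sets can be described
exactly. On the torus the metric is arbitrarily close to the flat one.
Two consequences hold in every dimension larger than one. Observability on all
time intervals does not imply observability from time sets of positive
measure, and observability in large time does not imply observability in small
time. The obstruction is a wave, produced by an arithmetic resonance, which
travels at finite speed. We apply the result to intermittent damping.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold. Assume that the
solutions of
\begin{equation}\label{sys}
 i\partial_tu+\Delta_gu=0,\qquad u(0)=u_0\in L^2(M),
\end{equation}
are observed on an open set $\omega\subset M$ with a time-dependent intensity
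$\alpha$. Here $\alpha$ is a \emph{signal}, by which we mean a nonnegative
function in $L^\infty(\RR)$ with compact support. We are interested in the
existence of $c>0$ such that
\begin{equation}\label{obs}
 \int_\RR\alpha(t)\|u(t)\|_{L^2(\omega)}^2\,dt\geq c\|u_0\|_{L^2(M)}^2
 \qquad\text{for all }u_0.
\end{equation}
If \eqref{obs} holds for $\alpha=1_E$, we say that \eqref{sys} is observable
from $E\times\omega$. High frequencies travel arbitrarily fast, so one may
expect the choice of $E$ to be irrelevant. This leads to two questions.
\begin{itemize}
\item[(Q1)] Does observability from $(0,T)\times\omega$ for all $T>0$ imply
observability from $E\times\omega$ for all $E$ of positive measure?
\item[(Q2)] Does observability from $(0,T)\times\omega$ for one $T>0$ imply it
for all $T>0$?
\end{itemize}

The known results point to positive answers. Observability holds in every time
under the geometric control condition \cite{Lebeau}, on flat tori
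\cite{Jaffard,AM}, on negatively curved surfaces \cite{DJN}, and in the disk
when $\omega$ touches the boundary \cite{ALM}; see also the survey
\cite{Laurent}. Burq and Zhu replaced the time interval by any set of positive
measure, first on tori \cite{BZhu1} and then whenever a resolvent estimate
holds with a constant tending to zero at high frequency \cite{BZhu2}. They
remark that this covers every known case except the disk, where they expect
the same conclusion. For the heat equation the corresponding statement is
proved in \cite{PW}. In general, however, resolvent estimates only characterize
observability in \emph{some} time \cite{BZworski,Miller}. Positive minimal
times are known for subelliptic operators \cite{BS,FL} (see also \cite{BHT})
and for the harmonic oscillator \cite{HWW}. We know of no published answer to
(Q1) or (Q2) for the Laplacian of a closed Riemannian manifold.

\medskip

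This paper answers both questions negatively, already for surfaces.

\begin{theorem}\label{main}
Let $\delta=1/400$. Every closed connected surface $M$ carries a $C^\infty$
metric $g$ with the following property. For every nonempty compact set
$K=-K\subset[-\delta,\delta]$ there is an open set $\omega\subset M$ such that
a signal $\alpha$ satisfies \eqref{obs} if and only if
\begin{equation}\label{crit}
 \int_{\{t\,\mid\,\psi+t\notin K+2\pi\ZZ\}}\alpha(t)\,dt>0
 \qquad\text{for every }\psi\in\RR .
\end{equation}
The set $\omega$ meets all geodesics but one. If $M$ is the torus, $g$ can be
taken arbitrarily $C^\infty$-close to the standard flat metric.
\end{theorem}

A Cantor set $K$ of positive measure settles (Q1), and an interval settles
(Q2). Products give the same conclusions in higher dimension
(Section~\ref{s:examples}).

Our starting point is the work of Hante, Sigalotti and Tucsnak on intermittent
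damping \cite{HST}, where inequalities of the form \eqref{obs} are used to
obtain stability. Two of their observations guide us. On a string, a
travelling wave can avoid the damping at all the times when it is switched on
\cite[Example~2.1]{HST}. For the Schr\"odinger equation no single solution can
do so, because of Privalov's theorem \cite[Example~4.1]{HST}. We build a
surface on which a \emph{sequence} of solutions of \eqref{sys} behaves like
the travelling wave of the string. We then show that there is no other
obstruction at high frequency, and Privalov's theorem takes care of the
remaining frequencies.

The metric (Section~\ref{s:metric}) is obtained by adding a sequence of very
shallow bumps to a flat cylinder. Each bump guides modes labelled by two
integers. We arrange that one level curve of their eigenvalue contains many
consecutive points of a lattice parabola. This is the arithmetic behind the
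Talbot effect \cite{BK} and the quantum resonances of the kicked rotor
\cite{IS}. These modes can be superposed into thin stripes, and a small
detuning makes the stripes drift at speed one (Section~\ref{s:necessary}).

The main difficulty is that the drift speed is proportional to the frequency.
Stripes of lower frequency in the same bump would move more slowly, and would
destroy observability in every time. We rule them out by making the
discriminant of the parabola a quadratic non-residue modulo many primes. The
sufficiency of \eqref{crit} is then proved in Section~\ref{s:sufficient}.

\section{Preliminaries}

Set $H=-\Delta_g$, $\TT=\RR/2\pi\ZZ$ and $L=200$, so that $2\delta=1/L$. The
symbol $\lesssim$ denotes an inequality up to an absolute constant. The first
lemma is the argument of \cite[Example~4.1]{HST}.

\begin{lemma}\label{lem:ucp}
Let $\alpha\neq0$ and let $\omega$ be open and nonempty. If the left-hand side
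of \eqref{obs} vanishes, then $u_0=0$.
\end{lemma}

\begin{proof}
For $v\in L^2(\omega)$, the function $t\mapsto\langle e^{-itH}u_0,v\rangle$ is
bounded and holomorphic in the lower half-plane, and continuous up to $\RR$.
It vanishes on a subset of $\RR$ of positive measure, hence identically by
Privalov's theorem. Thus each spectral component of $u_0$ vanishes on
$\omega$, and is zero by elliptic unique continuation.
\end{proof}

The next lemma reduces estimates to spectral windows of bounded width, in the
spirit of the wave packet criterion of \cite{RTTT}.

\begin{lemma}\label{lem:window}
For every signal $\alpha$ there is a function $\varpi$, with $\varpi(R)\to0$
as $R\to\infty$, such that the following holds. Let $V\in L^\infty(M)$ be real
and set $\mathcal Q(u_0)=\int\alpha(t)\int_MV|u(t)|^2\,dt$. Let $\kappa\geq0$
and assume that $\mathcal Q(u_0)\leq\kappa\|u_0\|^2$ whenever $u_0$ has its
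spectrum in an interval $[\lambda^2-R,\lambda^2+R]$ with $\lambda\geq1$. Then
$$\limsup_{j\to\infty}\mathcal Q(u_0^j)\leq\kappa+\|V\|_\infty\varpi(R)$$
for every sequence of unit vectors $u_0^j$ converging weakly to zero.
\end{lemma}

\begin{proof}
Take a real $\vartheta\in C_c^\infty(-1,1)$ with $\int\vartheta^2=1$, and let
$\Pi_E=R^{-1/2}\vartheta((H-E)/R)$. The functions
$k_R(s)=R|\hat\vartheta(Rs)|^2/2\pi$ form an approximate identity. Expanding
in eigenfunctions, we get $\int\|\Pi_Eu_0\|^2dE=\|u_0\|^2$ and
$$\int\mathcal Q(\Pi_Eu_0)\,dE=\int(\alpha*k_R)(t)\int_MV|u(t)|^2\,dt .$$
Along the sequence, the contribution of $E<1$ tends to zero. We may therefore
take $\varpi(R)=\|\alpha*k_R-\alpha\|_{L^1}$.
\end{proof}

We also need an elementary inequality of large sieve type (cf.~\cite{DL}).

\begin{lemma}\label{lem:sieve}
If $h\in L^2(\TT)$ has at most six nonzero Fourier coefficients in each
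interval of length $L$, then
$\int_{|\psi|\leq2\delta}|h|^2\leq\frac18\int_\TT|h|^2$.
\end{lemma}

\begin{proof}
The Fej\'er kernel $\sum_{|j|<L}(1-|j|/L)e^{ij\psi}$ is nonnegative, and is at
least $L/2$ for $|\psi|\leq1/L$. By Schur's test, its integral against $|h|^2$
is at most $12\int|h|^2$. Finally, $24/L\leq1/8$.
\end{proof}

A \emph{profile} is a function $Q\in C_c^\infty((-\frac12,\frac32);[0,1])$ such
that $\{Q=1\}=[0,1]$ and $Q'\neq0$ wherever $0<Q<1$. For $0<e<1$ and
$0\leq s\leq1$ let
$$S(e)=\frac1\pi\int_\RR(Q-e)_+^{1/2},\qquad
  S_-(e)=\int_{-\infty}^0(Q-e)_+^{1/2},\qquad
  W(e,s)=S_-(e)+s\sqrt{1-e},$$
and let $\tau(e)=\int_{\{e<Q<1\}}(Q-e)^{-1/2}$. The following classical facts
are the Bohr--Sommerfeld rule at regular energies \cite{HR,CdV} and the WKB
approximation with two simple turning points \cite[Chapters~11 and~13]{Olver}.
The Dirichlet conditions lie in the forbidden region and only contribute
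exponentially small errors.

\begin{lemma}\label{lem:BS}
Let $Q$ be a profile. Denote by $-e_m(\hbar)$ the Dirichlet eigenvalue of
$-\hbar^2\partial_s^2-Q$ on $(-1,2)$ whose eigenfunction has $m$ zeros. As
$\hbar\to0$, the number $e=e_m(\hbar)$ stays in a compact subset of $(0,1)$ if
and only if $\hbar m$ stays in a compact subset of $(0,S(0))$. There is
$\sigma\in C^\infty(0,1)$ such that, uniformly in this regime,
$$S(e)/\hbar+\hbar\sigma(e)=m+\tfrac12+O(\hbar^2).$$
The eigenfunction can be normalized so as to equal
$\sin(W(e,s)/\hbar+\pi/4)+o(1)$ uniformly on $[0,1]$. Its squared $L^2$ norm
outside $[0,1]$ is then at most $\tau(e)+o(1)$.
\end{lemma}

\section{Construction of the metric}\label{s:metric}

We construct one bump for each integer $n\geq n_0$, where $n_0$ is a large
absolute constant. For the moment $n$ is fixed and is omitted from the
notation. Write $S_0=S(\frac12)$, $S_1=-S'(\frac12)$ and $S_2=S''(\frac12)$.

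\begin{lemma}\label{lem:profile}
There is a profile such that
\begin{equation}\label{profile}
 \tau(\tfrac12)\leq\frac1n,\qquad
 S_2\geq n^2\big(1+|S_-''(\tfrac12)|\big),\qquad
 S'''(\tfrac12)=S''''(\tfrac12)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Start from any profile and compress its two flanks until their lengths are at
most $1/4$ and $\tau(\frac12)\leq1/2n$. The right flank is described by
$s=1+\int_Q^1w(v)\,dv$, with $w$ smooth and positive on $(0,1)$. Replace $w$ by
$w+w_1$, where $w_1\in C_c^\infty(\frac12,\frac34)$ and $|w_1|\leq w/2$. We
obtain a profile with the same $S_-$ and with $\tau(\frac12)\leq1/n$. The
derivative $S^{(i)}(\frac12)$ changes by a fixed nonzero multiple of the
moment $\int(v-\frac12)^{1/2-i}w_1\,dv$.

Choose $\phi_2,\phi_3,\phi_4\in C_c^\infty(0,1)$ with
$\int v^{1/2-i}\phi_j\,dv=\delta_{ij}$ for $2\leq i,j\leq4$. Then
$$w_1(v)=\sum_{j=2}^4a_jt^{j-3/2}\phi_j\big((v-\tfrac12)/t\big)$$
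has the prescribed moments $a_2,a_3,a_4$, and tends uniformly to zero as
$t\to0$. So the three derivatives can be given arbitrary values.
\end{proof}

Fix such a profile. The numbers $S_0$ and $S_1$ lie between two positive
absolute constants. Given $\ell\in[2^{-n-4},2^{-n-3}]$ and a small $\eps>0$,
set
$$a(x)=1+\eps Q(x/\ell),\quad I=(-\ell,2\ell),\quad J=[0,\ell],\quad
  J'=[\ell/n,\ell-\ell/n].$$
From now on $O(\cdot)$, $o(\cdot)$ and $\sim$ refer to the limit $\eps\to0$
with $n$ and $Q$ fixed, uniformly in $\ell$.

For the metric $a(x)(dx^2+d\ph^2)$ on $I\times\TT$, the operator $H$ acts on
the $k$-th Fourier coefficient in $\ph$ as $a^{-1}(k^2-\partial_x^2)$. Let
$H_k$ be its Dirichlet realization on $I$. For $\lambda>0$ put
$$\hbar=\frac1{\lambda\ell\sqrt\eps},\quad
  e=\frac{k^2-\lambda^2}{\eps\lambda^2},\quad
  p_k=\big((1+\eps)\lambda^2-k^2\big)_+^{1/2},\quad
  \Theta(\lambda,k)=\frac{S(e)}\hbar+\hbar\sigma(e).$$
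Then $\lambda^2$ is an eigenvalue of $H_k$ exactly when $e=e_m(\hbar)$ for some
$m$. In the regime of Lemma~\ref{lem:BS} this gives
\begin{equation}\label{quant}
 \Theta(\lambda,k)=m+\tfrac12+O(\hbar^2).
\end{equation}

Let $\chi$ and $\zeta$ be smooth cut-offs with values in $[0,1]$, given by
functions of $x/\ell$ which do not depend on $\ell$ or $\eps$. We take $\chi$
supported in the interior of $J$ and equal to one on $J'$. We take $\zeta$
supported in $\ell[-\frac56,\frac{11}6]$ and equal to one on
$\ell[-\frac23,\frac53]$.

\begin{lemma}\label{lem:local}
Let $v''+(\lambda^2a-k^2)v=f$ on $I$, and let
$X=\|v\|_{L^2(I)}+\|f\|_{L^2(I)}$.
\begin{itemize}
\item[(i)] There is $\rho\geq1$, depending only on $n$, such that the part of
$\chi v$ with frequencies outside $\{\xi\mid||\xi|-p_k|\leq\rho/\ell\}$ has
$L^2$ norm at most $X/n$.
\item[(ii)] If $\eps$ is small, $e\geq1/8$ and $\hbar\leq2\sqrt\eps$, then
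$\|[\partial_x^2,\zeta]v\|_{L^2}\leq X/n$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Rescale to $\ell=1$. This multiplies $f$ by $\ell^2\leq1$ and turns $p_k$
into $p=\ell p_k$. On $J$ we have $v''+\kappa v=f$, with $\kappa$ constant and
$\kappa_+=p^2$. By Caccioppoli's inequality,
$\|(\partial^2+\kappa)(\chi v)\|\leq C_n(1+p)X$. If $||\xi|-p|\geq\rho\geq1$,
then $|\xi^2-\kappa|\geq\rho\max(1,p)$. So $\rho=1+2nC_n$ is suitable.

(ii) Where $Q=0$ the equation reads $v''-e(\hbar\ell)^{-2}v=f$. Write $v$ there
as the convolution of $f$ with the decaying fundamental solution, plus two
real exponentials. The support of $\zeta'$ is at distance at least $\ell/6$
from the ends of this region, so
$\|[\partial_x^2,\zeta]v\|\lesssim\hbar\|f\|+\hbar^3\ell^{-2}\|v\|=o(1)X$.
\end{proof}

We now choose $\ell$ and $\eps$. The leading term of $\Theta$ is
$\lambda F(k/\lambda)$, where $F(c)=\ell\sqrt\eps\,S((c^2-1)/\eps)$. The value
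$e=\frac12$ corresponds to $k/\lambda=c_*:=\sqrt{1+\eps/2}$, and to the slope
$k/p_k=G:=c_*\sqrt{2/\eps}$. The second order Taylor polynomial of $F$ at $c_*$
is $F_0-N(c-c_*)+\lambda_*(c-c_*)^2$, with
\begin{equation}\label{sizes}
 F_0=\ell S_0\eps^{1/2},\qquad N=2c_*\ell S_1\eps^{-1/2},\qquad
 \lambda_*\sim2\ell S_2\eps^{-3/2}.
\end{equation}
Define
$$\eta=\frac N{2\lambda_*}\sim\frac{S_1\eps}{2S_2},\quad
  B=2c_*\lambda_*+N-\eta,\quad D=4F_0\lambda_*-(N-\eta)^2,\quad
  \Gamma=\frac{B^2+D}2 .$$
Let $Y=C_0\rho S_2$, where $C_0$ is a large absolute constant.

\begin{lemma}\label{lem:arith}
There are pairs $(\ell,\eps)$, with $\eps$ arbitrarily small, such that $B$ is
an even integer, $D$ is an integer congruent to $2$ modulo $4$, and $-D$ is a
quadratic non-residue modulo every odd prime not exceeding $Y$. In that case
$\Gamma$ is an integer with no prime factor up to $Y$.
\end{lemma}

\begin{proof}
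The numbers $F_0$, $N$, $\lambda_*$ are linear in $\ell$, and $\eta$ does not
depend on $\ell$. Fixing a large even value of $B$ thus determines $\ell$ as a
continuous function of $\eps$, with $\ell\sim B\eps^{3/2}/4S_2$. Along this
curve $D\sim(8S_0S_2-4S_1^2)\ell^2/\eps$, which is asymptotic to a positive
multiple of $\ell^{4/3}B^{2/3}$. As $\ell$ runs through its range, $D$ covers
an interval whose length tends to infinity with $B$. The Chinese remainder
theorem gives the required value of $D$.

Then $\Gamma$ is odd. If an odd prime divides $\Gamma$, then $-D\equiv B^2$
modulo that prime, which must therefore exceed $Y$.
\end{proof}

We only use such pairs. Write $r=\lambda/\lambda_*$ and $y=k-c_*\lambda$. A
direct computation gives
\begin{equation}\label{Psi}
 \Psi_r(k):=\frac{k^2}r-Bk+\frac{r\Gamma}2=F_0\lambda-(N-\eta)y+\frac{y^2}r .
\end{equation}
For every $r$, the polynomial $\Psi_r$ has discriminant $B^2-2\Gamma=-D$.

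Assume that $r$, $1/r$ and $y$ are $O(1)$. Then
$k/\lambda-c_*=O(\eps^{3/2})$, $e-\frac12=O(\eps^{1/2})$, and $\hbar$ is of
order $\eps$. By the last condition in \eqref{profile}, replacing $F$ by its
Taylor polynomial changes $\Theta$ by $\hbar^{-1}O(\eps^{5/2})$. Hence
\begin{equation}\label{expansion}
 \Theta(\lambda,k)=\Psi_r(k)-\eta y+\hbar\sigma(\tfrac12)+o(\eps).
\end{equation}
Under the weaker assumptions $1/r=O(1)$ and $e=\frac12+o(1)$, differentiation
gives
\begin{equation}\label{derivatives}
 \frac{\partial\Theta}{\partial(\lambda^2)}\sim\frac N{2\lambda}=\frac\eta r,
 \qquad \partial_k^2\big(\lambda F(k/\lambda)\big)\sim\frac2r,\qquad
 \hbar=O(\eps/r).
\end{equation}
Let now $r$ be a bounded positive integer. By \eqref{expansion} and
\eqref{derivatives} there is a number $\Lambda_r$ with the following property.
If $k-c_*r\lambda_*=O(1)$ and $\mu^2-r^2\lambda_*^2=O(1)$, then
$\Lambda_r+rk-r^2\lambda_*^2=O(1)$ and
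\begin{equation}\label{linear}
 \Theta(\mu,k)=\Psi_r(k)+\frac\eta r\big(\mu^2-\Lambda_r-rk+o(1)\big).
\end{equation}
So the eigenvalues are almost affine in $k$ wherever
$\Psi_r(k)\in\ZZ+\frac12$. The next proposition shows that no other
coincidence of eigenvalues will matter.

\begin{definition}
Let $\lambda\geq1$. An integer $k$ is \emph{guided} if
$|e-\frac12|\leq\frac14$ and $\hbar\leq\sqrt\eps$. It is \emph{resonant} if
$H_k$ has an eigenvalue in $[\lambda^2-n,\lambda^2+n]$. Three integers
$k_1<k_2<k_3\leq k_1+L$ are \emph{aligned} if all $p_{k_i}$ are positive and
the two slopes $(p_{k_{i+1}}-p_{k_i})/(k_{i+1}-k_i)$ are both within
$2\rho/\ell$ of $-G$, or both within $2\rho/\ell$ of $G$.
\end{definition}

\begin{proposition}\label{prop:modes}
Let $\eps$ be small enough. For every $\lambda\geq1$ there is a partition
$\ZZ=\Ac\cup\Bc\cup\Nc$ with the following properties.
\begin{itemize}
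\item[(a)] $\Nc$ is the set of guided integers which are not resonant.
\item[(b)] $\Ac$ contains no aligned triple.
\item[(c)] If $\Bc$ is not empty, then $\operatorname{dist}(\Ac,\Bc)\geq n$ and
$\lambda\sim r_0\lambda_*$ for an integer $1\leq r_0\lesssim1$. Moreover
$\Bc=\Bc^+\cup(-\Bc^+)$, where $\Bc^+$ lies in an interval of length $5n$. Each
$k\in\Bc^+$ is guided and satisfies $y=O(1)$. The operator $H_k$ has exactly
one eigenvalue $E_k$ in $[\lambda^2-n,\lambda^2+n]$, and
$|E_k-\Lambda_{r_0}-r_0k|\leq1/n$. If $r_0\geq2$, the elements of $\Bc^+$ are
all congruent modulo some prime.
\end{itemize}
\end{proposition}

\begin{proof}
Define $\Nc$ by (a). If $\ZZ\setminus\Nc$ contains no aligned triple, take
$\Bc=\emptyset$. Otherwise let $k_1,k_2,k_3$ be one. By the symmetry
$k\mapsto-k$ we may assume that its slopes are close to $-G$.

\emph{Step 1: location of the triple.} The function $k\mapsto p_k$ is concave
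where it is positive. So its derivative $-k_2/p_{k_2}$ at $k_2$ is within
$2\rho/\ell$ of $-G$. On $[k_2,k_3]$ we then have
$-\partial_k^2p_k\gtrsim G^3/\lambda$. Comparing the derivative at $k_2$ with
the second slope yields $G^3/\lambda\lesssim\rho/\ell$. Also, as a function of
$k/\lambda$, the quotient $k/p_k$ has derivative comparable to $G^3$ wherever
it is comparable to $G$. Using \eqref{sizes} we get
\begin{equation}\label{location}
 1/r\lesssim\rho S_2,\qquad|k_i-c_*\lambda|\lesssim\rho S_2r .
\end{equation}
In particular $e=\frac12+O(\eps^{1/2})$ and $\hbar=O(\eps)$. The $k_i$ are
therefore guided, hence resonant. By \eqref{quant} and \eqref{derivatives}
there are integers $m_i$ with
\begin{equation}\label{near}
 |\Theta(\lambda,k_i)-m_i-\tfrac12|\leq2n\eta/r .
\end{equation}

Let $q$ be the polynomial of degree at most two such that
$q(k_i)=m_i+\frac12$. Let $P=2(k_2-k_1)(k_3-k_2)(k_3-k_1)\leq2L^3$. Then $Pq$
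has integer coefficients; call $A$ its coefficient of $k^2$. Taking second
divided differences in \eqref{near} and using \eqref{derivatives}, we find
$A/P\sim1/r$. Thus $A\geq1$ and $r\lesssim1$. By \eqref{location}, $A\leq Y$
if $C_0$ is large. Set $r_0=P/A$.

\emph{Step 2: $q$ has discriminant $-D$.} Now \eqref{expansion} applies.
Together with \eqref{near}, it shows that the three values
$(\Psi_r-q)(k_i)$ are $O(\eps)$, and that they differ from one another by
$\lesssim n\eta/r$. Let $\theta=1/r-1/r_0$, $w=\Psi_r'(k_1)$ and
$w_0=q'(k_1)$. Then
\begin{equation}\label{close}
 |\theta|+|w-w_0|\lesssim n\eta/r,\qquad(\Psi_r-q)(k_1)=O(\eps).
\end{equation}
By \eqref{Psi}, $w\sim-N$ and $q(k_1)\sim F_0\lambda$. Let $-D_0$ be the
discriminant of $q$. Computing both discriminants at $k_1$ gives
\begin{equation}\label{disc}
 D_0-D=(w^2-w_0^2)-4q(k_1)\theta+O(\eps).
\end{equation}
The first term is $O(N\eta)=o(1)$. The second has modulus
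$\lesssim nF_0\lambda_*\eta\lesssim n\ell^2$. Since $P^2(D_0-D)$ is an integer
and $n\ell^2$ is small, $D_0=D$.

\emph{Step 3: $r_0$ is bounded below.} The integer polynomial $Pq$ has
discriminant $-P^2D$. So $X^2\equiv-P^2D\pmod{4A}$ for some integer $X$. Let
$\mathfrak p\leq Y$ be a prime, and let $\mathfrak p^v$ be its exact power in
$P$. If $\mathfrak p$ is odd and $\mathfrak p^{2v+1}$ divides $A$, then $-D$ is
a square modulo $\mathfrak p$, which is excluded. If $\mathfrak p=2$ and
$2^{2v}$ divides $A$, then $X^2$ has odd $2$-adic valuation, which is
impossible. As $A\leq Y$, it follows that $A$ divides $P^2$. Hence
$r_0\geq1/P$, and $1/r\lesssim1$.

\emph{Step 4: $q=\Psi_{r_0}$ and $r_0$ is an integer.} Returning to
\eqref{disc} and \eqref{close}, we now have
$F_0\lambda|\theta|\lesssim nN\eta$. Therefore
$$k_1|\theta|\lesssim nN\eta/F_0\lesssim n/S_2\leq1/n .$$
The coefficients of $k$ in $\Psi_r$ and in $q$ differ by $w-w_0-2k_1\theta$.
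This number lies in $P^{-1}\ZZ$ and has modulus $\lesssim1/n$, so it vanishes.
Thus $q$ and $\Psi_{r_0}$ have the same two leading coefficients and the same
discriminant, and $q=\Psi_{r_0}$.

Write $r_0=r_1/r_2$ in lowest terms. Then $r_2$ divides $A$, so $r_2\leq Y$.
Since $2r_1\Psi_{r_0}(k_1)$ is an integer, $r_2$ divides $r_1^2\Gamma$.
Lemma~\ref{lem:arith} gives $r_2=1$.

\emph{Step 5: definition of $\Bc$.} We have
$\lambda-r_0\lambda_*=O(\lambda\theta)=O(1)$. Between these two frequencies,
the derivative of \eqref{Psi} with respect to $\lambda$, at $k=k_1$, is
$\sim N$. So \eqref{close} gives $\lambda-r_0\lambda_*=O(\eps/N)$, that is,
$\lambda^2-r_0^2\lambda_*^2=O(1)$.

By Step 1 there is $C_1=O(1)$ such that all aligned triples of positive
integers outside $\Nc$ satisfy $|y|\leq C_1$. Let $\Bc^+$ be the set of
resonant integers with $|y|\leq C_1+4n$. All integers in this range are
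guided, and \eqref{linear} applies to them with $r=r_0$. Note that
$2r_0\Psi_{r_0}(k)\in\ZZ$. By \eqref{quant}, an eigenvalue of $H_k$ in
$[\lambda^2-n,\lambda^2+n]$ must have $m+\frac12=\Psi_{r_0}(k)$. It is
therefore unique, and it equals $\Lambda_{r_0}+r_0k+o(1)$. Hence
$|k-k_1|\leq2n+1$ on $\Bc^+$, and all other integers with $|k-k_1|\leq4n$
belong to $\Nc$. With $\Ac=\ZZ\setminus(\Bc\cup\Nc)$, this proves (b), and (c)
except for its last claim.

For $k\in\Bc^+$, the number $2k^2/r_0+r_0\Gamma$ is an odd integer. If $r_0=2$,
this forces $k$ to be odd. If $r_0\geq3$, then $r_0/\gcd(r_0,2)$ is larger than
one and divides $k^2$, so its prime factors divide $k$.
\end{proof}

We finally fix $\eps=\eps_n$. We take it so small that the statements above
hold, that $\|a-1\|_{C^n}\leq2^{-n}$, and that the finitely many terms $o(1)$
in Sections~\ref{s:necessary} and~\ref{s:sufficient} are at most $1/n$. Those
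terms depend neither on $K$ nor on $\alpha$.

Give $M$ a metric containing the flat cylinder $(-1,1)\times\TT$; on the torus
take the standard metric. Translate the $n$-th bump by $2^{-n}$ in $x$. The
translated intervals $I_n$ are disjoint, and on $I_n\times\TT$ we use the
metric $a(dx^2+d\ph^2)$. This defines a $C^\infty$ metric $g$. It is
arbitrarily $C^\infty$-close to the initial one when $n_0$ is large.

In the coordinate of the $n$-th bump, introduce the affine function
$$\gamma(x)=-2c_*\ell\eps^{-1/2}\,\partial_eW(\tfrac12,x/\ell),$$
whose slope is $G$. Regarding $K$ as a subset of $\TT$, define the stripes
$$Z_n=\{(x,\ph)\in J'\times\TT\mid\ph-\gamma(x)\in K\ \text{or}\
  \ph+\gamma(x)\in K\}.$$
The union of the translated sets $Z_n$ and of the circle $\{0\}\times\TT$ on
which they accumulate is closed. We let $\omega$ be its complement.

A geodesic which avoids $\omega$ and is not the limit circle must stay in one
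of the flat cylinders $J_n'\times\TT$. It is then a circle on which $x$ is
constant, and no such circle is contained in $Z_n$. So the limit circle is the
only geodesic avoiding $\omega$.

\section{Failure of observability through travelling waves}\label{s:necessary}

\begin{proposition}\label{prop:necessary}
If \eqref{obs} holds, then so does \eqref{crit}.
\end{proposition}

\begin{proof}
Fix a trigonometric polynomial $h(\psi)=\sum_{|j|\leq d}h_je^{ij\psi}$, and
work in the $n$-th bump with $n\geq d$. Below, $C$ depends only on $h$ and
$\alpha$. Let $k_0$ be an integer nearest to $c_*\lambda_*$.

Since $\Gamma$ is odd, $\Psi_1(k)\in\ZZ+\frac12$ for every $k$. Take $k=k_0+j$
with $|j|\leq n$, and $m=\Psi_1(k)-\frac12$. By \eqref{linear} and
Lemma~\ref{lem:BS}, the difference $e-e_m(\hbar)$ changes sign as the squared
frequency runs through $\Lambda_1+k+[-1/n,1/n]$. So $H_k$ has an eigenvalue
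$E_k$ in this interval. Let $\Phi_k$ be the eigenfunction, normalized as in
Lemma~\ref{lem:BS}. By \eqref{profile},
$\|\Phi_k\|_{L^2(I\setminus J')}^2\lesssim\ell/n$.

We compute the phase $W(e,s)/\hbar$ of $\Phi_k$ on $J$, where $s=x/\ell$. Its
derivative with respect to the frequency is $O(\eps^{-1/2})$, and
$\sqrt{E_k}-\lambda_*=O(\eps^{3/2})$. We may thus evaluate it at $\lambda_*$.
With $y=k-c_*\lambda_*$, Taylor's formula and \eqref{sizes} give
$$\frac{W(e,s)}\hbar=\lambda_*\ell\sqrt\eps\,W(\tfrac12,s)-\gamma(x)y
  +\frac{\partial_e^2W(\frac12,s)}{S_2}\,y^2+o(1).$$
By \eqref{profile}, the coefficient of $y^2$ has modulus at most $n^{-2}$.
Hence there is a real function $\vartheta$, independent of $j$, such that
$$|\Phi_{k_0+j}-\sin(\vartheta-j\gamma)|\leq C/n\quad\text{on }J,
  \qquad|j|\leq d .$$

Let $v(t)=\sum_jh_je^{-itE_{k_0+j}}\zeta\Phi_{k_0+j}e^{i(k_0+j)\ph}$, and let
$u$ solve \eqref{sys} with $u_0=v(0)$. By Lemma~\ref{lem:local}(ii) and
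Duhamel's formula, $\|u(t)-v(t)\|\leq C\sqrt\ell/n$ on the support of $\alpha$.
For such $t$ we have, on $J\times\TT$,
$$|v(t)|\leq|h(\ph-\gamma-t)|+|h(\ph+\gamma-t)|+C/n .$$
On $\omega\cap(J'\times\TT)$, neither of the points $\ph\pm\gamma$ belongs to
$K$. Therefore
$$\|u(t)\|_{L^2(\omega)}^2\lesssim
  \ell\int_{\TT\setminus K}|h(\psi-t)|^2\,d\psi+C\ell/n .$$
Orthogonality in $\ph$ gives $\|u_0\|^2\gtrsim\ell\int_\TT|h|^2$.

Denote by $m_\alpha(\psi)$ the integral in \eqref{crit}. Inserting these bounds
in \eqref{obs} and letting $n\to\infty$, we obtain
$\int m_\alpha|h|^2\gtrsim c\int|h|^2$. Since $h$ is arbitrary and $m_\alpha$
is continuous, $m_\alpha$ is positive everywhere.
\end{proof}

\section{Observability in the absence of hidden waves}\label{s:sufficient}

Throughout this section we make the following assumption.

\begin{hypothesis}\label{hyp}
The signal $\alpha$ is supported in $[-T,T]$ and satisfies \eqref{crit}.
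\end{hypothesis}

Let $b(\psi)=\min(1,\operatorname{dist}(\psi,K)/\delta)$ on $\TT$. This
function is even, vanishes exactly on $K$, and equals one for
$|\psi|\geq2\delta$. By Hypothesis~\ref{hyp} and compactness,
\begin{equation}\label{lower}
 \inf_{\psi\in\TT}\int\alpha(t)b(\psi+t)\,dt>0 .
\end{equation}
We first prove an estimate in each bump, uniformly with respect to the
frequency.

\begin{proposition}\label{prop:bump}
There are a constant $C_\alpha$ and a sequence $\kappa_n\downarrow0$ with the
following property. Let $\lambda\geq1$ and let $u$ be a smooth solution of
\eqref{sys}. Set
$$X_n(t)=\int_{I_n\times\TT}\big(|u(t)|^2+|(H-\lambda^2)u(t)|^2\big),\qquad
  \Ec_n=X_n(0)+\int_{-T}^TX_n(t)\,dt .$$
Then
$$\int\alpha(t)\|u(t)\|_{L^2(J_n\times\TT)}^2\,dt\leq
  C_\alpha\int\alpha(t)\|u(t)\|_{L^2(\omega\cap(J_n\times\TT))}^2\,dt
  +\kappa_n\Ec_n .$$
\end{proposition}

\begin{proof}
Call a function of $t$ \emph{negligible} if its $L^1(-T,T)$ norm is at most
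$\kappa_n\Ec_n$, for a sequence $\kappa_n\to0$ independent of $u$ and
$\lambda$. On $J\times\TT$ we use the measure $dx\,d\ph$ and the weight
$\beta=b(\ph-\gamma)b(\ph+\gamma)$. We have $\beta\leq1_\omega$ and
$(J\setminus J')\times\TT\subset\omega$. So it is enough to show that, up to
negligible terms,
\begin{equation}\label{goal}
 \int\alpha(t)\iint\chi^2\beta|u|^2\,dt\geq
 c_\alpha\int\alpha(t)\iint\chi^2|u|^2\,dt
\end{equation}
with $c_\alpha>0$ depending only on $\alpha$ and $K$.

\emph{Step 1: decomposition.} Write $u=\sum_ku_k(t,x)e^{ik\ph}$ and apply
Proposition~\ref{prop:modes}. By Lemma~\ref{lem:local}(ii),
$$\sum_{k\ \mathrm{guided}}\|(H_k-\lambda^2)(\zeta u_k)\|^2\lesssim X_n(t).$$
For $k\in\Bc$, let $\Phi_k$ now be the real eigenfunction associated with
$E_{|k|}$, normalized in $L^2(I,a\,dx)$, and let
$c_k(t)=\int\zeta u_k\Phi_ka\,dx$. The spectral theorem gives
$$\sum_{k\in\Nc}\|\zeta u_k\|^2+\sum_{k\in\Bc}\|\zeta u_k-c_k\Phi_k\|^2
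  \lesssim X_n(t)/n^2 .$$
Integration by parts shows that
$i\dot c_k=E_{|k|}c_k-\int u_k[\partial_x^2,\zeta]\Phi_k\,dx$. By
Lemma~\ref{lem:local}(ii), the last term is at most $\|u_k\|_{L^2(I)}/n$ in
modulus. Consequently, up to a function whose squared norm on $J\times\TT$ is
negligible, $u$ equals $u^\Ac+w^++w^-$, where
$$u^\Ac=\sum_{k\in\Ac}u_ke^{ik\ph},\qquad
  w^\pm=\sum_{k\in\pm\Bc^+}c_k(0)e^{-it(\Lambda_{r_0}+r_0|k|)}\Phi_ke^{ik\ph}.$$

The frequencies in $\ph$ of these three functions are at mutual distance at
least $n$. The weight $\beta$ is Lipschitz in $\ph$, uniformly in $x$ and $n$.
So all cross terms in \eqref{goal} are negligible, and we can treat the three
functions separately. Since $\beta$ is even in $\ph$, the case of $w^-$ is the
same as that of $w^+$.

\emph{Step 2: the modes in $\Ac$.} Let $v_k$ be the part of $\chi u_k$ with
frequencies in $\{||\xi|-p_k|\leq\rho/\ell\}$, and let
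$v=\sum_{k\in\Ac}v_ke^{ik\ph}$ on $\RR\times\TT$. By
Lemma~\ref{lem:local}(i), $\|\chi u^\Ac-v\|^2$ is negligible.

Use the coordinates $x$ and $\psi=\ph-\gamma(x)$, and take the Fourier
transform in $x$. At the frequency $\nu$, the coefficient of $e^{ik\psi}$
vanishes unless $k\in\Ac$ and $|\nu-kG\mp p_k|\leq\rho/\ell$ for one of the two
signs. Suppose that four such $k$, with the same sign, lie in an interval of
length $L$. Since $G>2\rho/\ell$, at most one of them has $p_k=0$, and three of
them are then aligned. This is impossible in $\Ac$.

So Lemma~\ref{lem:sieve} applies for every $\nu$. By Plancherel's theorem, the
set $\{|\ph-\gamma|\leq2\delta\}$ carries at most one eighth of $\|v\|^2$. The
same holds for $\{|\ph+\gamma|\leq2\delta\}$. Hence
$\iint\beta|v|^2\geq\frac34\|v\|^2$, which proves \eqref{goal} for $u^\Ac$.

\emph{Step 3: the modes in $\Bc^+$.} On $J$ we have
$\Phi_k=A_k^+e^{i\xi_kx}+A_k^-e^{-i\xi_kx}$, with $|A_k^\pm|^2\lesssim1/\ell$
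and $\xi_k=((1+\eps)E_k-k^2)^{1/2}$. Since $y=O(1)$ on $\Bc^+$, we have
$k/p_k=G+O(1)$ on the interval spanned by $\Bc^+$. Thus
\begin{equation}\label{xi}
 \xi_k-\xi_{k'}+G(k-k')=O(1),\qquad G=o(\xi_k)\qquad(k,k'\in\Bc^+).
\end{equation}
Define
$$h_\pm(x,\psi)=\sum_{k\in\Bc^+}c_k(0)A_k^\pm
  e^{\pm i(\xi_kx+k\gamma(x))}e^{ik\psi},$$
so that $|w^+|=|h_+(x,\ph-\gamma-r_0t)+h_-(x,\ph+\gamma-r_0t)|$. Let
$\bar b\geq\frac12$ be the mean value of $b$. We claim that, up to a negligible
term,
\begin{equation}\label{homog}
 \iint\chi^2\beta|w^+|^2\,dx\,d\ph
 =\bar b\sum_\pm\iint\chi^2\,b(\psi+r_0t)\,|h_\pm(x,\psi)|^2\,dx\,d\psi ,
\end{equation}
and that the same holds with $b$ and $\beta$ replaced by one.

To see this, replace $b$ by its Fej\'er mean of degree $n$, which causes a
negligible error. Then $\beta$ is a combination of the functions
$e^{ij(\ph-\gamma)}e^{ij'(\ph+\gamma)}$, $|j|,|j'|\leq n$, with coefficients
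bounded by one. Expand $|w^+|^2$ and integrate in $\ph$. By \eqref{xi}, the
surviving terms have the following frequencies in $x$:
\begin{itemize}
\item $2j'G+O(1)$ for the terms coming from $|h_+|^2$;
\item $-2jG+O(1)$ for the terms coming from $|h_-|^2$;
\item $\pm2\xi_k+O(G)$ for the mixed terms.
\end{itemize}
The terms of the first kind with $j'=0$ and those of the second kind with
$j=0$ give the right-hand side of \eqref{homog}. There are $O(1)$ other terms.
After an integration by parts in $x$, their sum is $o(1)\sum_k|c_k(0)|^2$. This
proves the claim.

If $r_0=1$, then \eqref{goal} for $w^+$ follows from \eqref{homog} and
\eqref{lower}. If $r_0\geq2$, then $|h_\pm(x,\cdot)|$ has period
$2\pi/\mathfrak p$ for some prime $\mathfrak p$. An arc of length $4\delta$ is
covered by at most $\mathfrak p/2$ periods. So
$\int b(\psi+r_0t)|h_\pm|^2d\psi\geq\frac12\int|h_\pm|^2d\psi$ for every $t$,
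and \eqref{goal} follows again.
\end{proof}

We conclude by the compactness--uniqueness method of \cite{BLR}. We use the
following propagation result \cite{DGL}; see also \cite[Section~3]{Laurent}.
Let $u^j$ be solutions of \eqref{sys} whose initial data converge weakly to
zero. Along a subsequence, for every nonnegative $\alpha\in C_c^\infty(\RR)$
there is a positive measure $\mu_\alpha$ on $S^*M$, invariant under the
geodesic flow, such that
$$\int\alpha(t)\langle\mathsf Au^j(t),u^j(t)\rangle\,dt
  \longrightarrow\int_{S^*M}\mathsf a\,d\mu_\alpha$$
for every classical pseudodifferential operator $\mathsf A$ of order zero with
principal symbol $\mathsf a$. The left-hand side is continuous in
$\alpha\in L^1(\RR)$, uniformly in $j$. The statement therefore extends to all
signals.

\begin{proof}[Proof of Theorem~\ref{main}]
In view of Proposition~\ref{prop:necessary}, it remains to prove \eqref{obs}
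under Hypothesis~\ref{hyp}. If it fails, there are solutions $u^j$ of norm one
such that $\int\alpha\|u^j\|_{L^2(\omega)}^2\,dt\to0$. By Lemma~\ref{lem:ucp}
and weak lower semicontinuity, their initial data converge weakly to zero.

The measure $\mu_\alpha$ vanishes over $\omega$, so it is carried by the only
geodesic avoiding $\omega$. Hence
$\int\alpha\|u^j\|_{L^2(J_n\times\TT)}^2\,dt\to0$ for each fixed $n$. Given
$n_1\geq n_0$, let $U=\bigcup_{n\geq n_1}J_n\times\TT$ and
$V=1_U-C_\alpha1_\omega$. In the notation of Lemma~\ref{lem:window}, we have
shown that
$$\mathcal Q(u^j(0))\longrightarrow\int\alpha(t)\,dt .$$

On the other hand, let $u_0$ have its spectrum in
$[\lambda^2-R,\lambda^2+R]$. Since the $I_n$ are disjoint,
$\sum_n\Ec_n\leq(1+2T)(1+R^2)\|u_0\|^2$. Summing Proposition~\ref{prop:bump}
over $n\geq n_1$ and applying Lemma~\ref{lem:window}, we obtain
$$\int\alpha(t)\,dt\leq\kappa_{n_1}(1+2T)(1+R^2)+(1+C_\alpha)\varpi(R).$$
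Letting first $n_1\to\infty$ and then $R\to\infty$ gives $\alpha=0$, which
contradicts \eqref{crit}.
\end{proof}

\section{Consequences for control and stabilization}\label{s:examples}

\begin{example} (Measurable time sets)
Let $K$ be a symmetric Cantor subset of $[-\delta,\delta]$ of positive
measure. No translate of $K+2\pi\ZZ$ contains almost all points of an
interval. So \eqref{sys} is observable from $(0,T)\times\omega$ for every
$T>0$. It is not observable from $K\times\omega$, although no nonzero solution
vanishes on that set. This answers (Q1). In particular, the resolvent
hypothesis in \cite[Theorem~1]{BZhu2} cannot be replaced by observability in
every time. \hfill$\diamond$
\end{example}

\begin{example} (Minimal time)
Let $K=[-\delta,\delta]$. Then \eqref{sys} is observable from
$(0,T)\times\omega$ if and only if $T>2\delta$. By duality, the same condition
characterizes exact controllability in $L^2(M)$ with controls in
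$L^2((0,T)\times\omega)$. This answers (Q2). Multiplying $g$ by a constant
gives any prescribed minimal time. \hfill$\diamond$
\end{example}

\begin{example} (Intermittent damping)
Let $\alpha\colon\RR\to[0,1]$ be measurable and $2\pi$-periodic, and consider
$$\partial_tz=i\Delta_gz-\alpha(t)1_\omega z .$$
This system is exponentially stable if and only if $\alpha1_{[0,2\pi]}$
satisfies \eqref{crit}.

Indeed, let $u$ solve \eqref{sys} with $u_0=z(0)$. The energy estimate
\cite[Lemma~2.1]{HST} reads
$$\|z(2\pi)\|^2\leq\|z(0)\|^2
  -\frac1{1+4\pi^2}\int_0^{2\pi}\alpha(t)\|u(t)\|_{L^2(\omega)}^2\,dt .$$
Under \eqref{crit} it gives a strict contraction over each period. If
\eqref{crit} fails, then by periodicity it fails for $\alpha1_{[0,T]}$ for
every $T$. Duhamel's formula gives
$\|z(T)-u(T)\|\leq\int_0^T\alpha\|u\|_{L^2(\omega)}\,dt$, so the damped
propagator has norm one at every time.

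Thus, when $K$ has positive measure, constant damping on $\omega$ is
exponentially stabilizing, whereas the persistently exciting damping
$\alpha=1_{K+2\pi\ZZ}$ is not. \hfill$\diamond$
\end{example}

\begin{remark}
Let $M'$ be any closed Riemannian manifold. Expanding in eigenfunctions of
$M'$, one sees that \eqref{obs} holds for $\omega\times M'\subset M\times M'$
if and only if it holds for $\omega\subset M$. The three examples therefore
exist in every dimension larger than one.

Our metric is not analytic, and the boundary of $\omega$ is not smooth. We make
no claim about analytic surfaces, about observation regions with smooth
boundary, or about planar domains. \hfill$\diamond$
\end{remark}

\end{document}
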